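# A short proof of the uniform Petrov–Khovanskii theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binyamini and Dor gave an explicit bound, linear in the degree, for the zeros of polynomial combinations of solutions of a Q-system, and hence for Abelian integrals. We give a direct proof, in which the linear dependence comes from Rolle's theorem and Crofton's formula. It uses neither their transformations of Q-systems nor the Binyamini–Novikov–Yakovenko counting theorem on which their proof rests. It also gives a polynomial slope and a doubly exponential constant term.

## 1. Results

Let $\Omega$ be an $\ell\times\ell$ matrix of rational 1-forms on $\mathbb P^m$ with polar locus $\Sigma$. Let $(t,\lambda)\in\mathbb C\times\mathbb C^{m-1}$ be affine coordinates. The system $dX=\Omega X$ is an *$(s,m,d,\ell)$-Q-system* ($s\ge2$, $d\ge1$) if it is:

- *integrable*: $d\Omega=\Omega\wedge\Omega$;
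- *regular*: a fundamental matrix $X$ grows at most polynomially along each real-analytic germ $(\mathbb R,0)\to\mathbb P^m$ that avoids $\Sigma$ away from $0$;
- *quasi-unipotent*: for each holomorphic germ $(\mathbb C,0)\to\mathbb P^m$ that avoids $\Sigma$ away from $0$, the monodromy along the image of a small circle has only roots of unity as eigenvalues;
- *defined over $\mathbb Q$*: the coefficients of $\Omega$ are fractions of integer polynomials of degree $\le d$, and the absolute values of all coefficients of these polynomials sum to at most $s$.

Let $\nu\ge1$ bound the number of points of $\Sigma$ on each line $\mathbb C\times\{\lambda\}\not\subset\Sigma$. Let $\mathcal N_k(\Omega)$ be the supremum of the number of isolated zeros, with multiplicity, of
$$f(t)=\sum_{i,j}p_{ij}(t)X_{ij}(t,\lambda),\qquad p_{ij}\in\mathbb C[t],\quad \deg p_{ij}\le k,\tag{1}$$
in an open triangle $T$. The supremum is over all $p_{ij}$, $\lambda$ and $T$ with $T\times\{\lambda\}$ disjoint from $\Sigma$.

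Let $\mathcal N(n,e)$ be the supremum of the number of isolated zeros of an Abelian integral $\int_{\delta_t}\omega$. Here $\delta_t\subset\{H=t\}$ is a continuous family of smooth real ovals, $\deg H\le n+1$ with $n\ge2$, and $\deg\omega\le e$.

**Previous results.** Varchenko [Va] and Khovanskii [Kh] proved that $\mathcal N(n,e)$ is finite. Petrov and Khovanskii obtained a bound linear in $e$ with a non-explicit constant term (see [Żo]). Binyamini, Novikov and Yakovenko [BNY] proved
$$\mathcal N_0(\Omega)\le s^{2^{\mathrm{Poly}(m,d,\ell)}},\qquad \mathcal N(n,n)\le 2^{2^{O(n^{61})}}.$$
The best explicit linear bounds known to us are those of Binyamini and Dor [BD]. With $\exp^+x=2^{O(x\log x)}$ and superscripts denoting iteration, they are
$$\mathcal N_k(\Omega)\le\frac{(3\nu)^{8^\nu\ell^2}-1}{3\nu-1}\,k+s^{\exp^+(\exp^+(4^{4^\nu\ell^2})d^5m^5)},\tag{2}$$
$$\mathcal N(n,e)\le \exp^{+2}(n^2)\,e+\exp^{+5}(n^2).\tag{3}$$
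(The arXiv version omits the factor $k$ in (2) by an evident misprint.) We know of no other proof of them.

**Theorem 1.** *For every $(s,m,d,\ell)$-Q-system,*
$$\mathcal N_k(\Omega)\le 10^5\,\nu^2\ell^8\,k+s^{(2dm\ell)^{O((m+\ell)^4)}}.$$

**Corollary 2.** $\ \mathcal N(n,e)\le n^{O(1)}e+2^{2^{O(n^8\log n)}}$.

All implied constants are absolute and effective. Corollary 2 implies (3). Theorem 1 implies (2), because $(m+\ell)^4\log(2dm\ell)=O(d\,m^5\ell^5)$ and $10^5\nu^2\ell^8\le(3\nu)^{8^\nu\ell^2-1}$ for $\ell\ge2$. For $\ell=1$, trivially $\mathcal N_k(\Omega)\le k$.

**What is new.** The proof in [BD] makes the singular points real by $\nu$ shifts and squarings. It then removes the polynomial coefficients one at a time. Each removal builds a new Q-system of squared rank and applies the main theorem of the sixty-page paper [BNY].

We work with the given system throughout. The new step is Lemma 3: for *fixed* polynomial coefficients, the functions (1) lie in a space of bounded dimension, and suitable Wronskians of this space have no zeros on each of $O(k)$ subintervals. Related uses of Wronskians and of integral geometry appear in [Pó, NY, BKLNZ].

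The rest adapts known ideas, with full proofs. Section 3 uses Petrov's trick on an annulus as in [RY, BNY]. Section 4 uses the principle of [Gr, BNY] that a semialgebraic quantity bounded along arcs has an explicit bound. The case $k=0$ reproves the counting theorem of [BNY]. Beyond classical analysis and algebra, Theorem 1 needs only the standard effective real algebraic geometry of [BPR], which [BNY] also uses.

## 2. Zeros on a segment

In Sections 2 and 3 there are no parameters. Consider a system $x'=A(t)x$, $x\in\mathbb C^\ell$, and a scalar polynomial $q\ne0$ such that $q$ and $qA$ are polynomial of degree $\le D$. Suppose that $S=\{q=0\}$ has $\nu\ge1$ points, and put $\rho(t)=\operatorname{dist}(t,S)$.

Solutions satisfy $x^{(j)}=A_jx$, where $A_0=I$ and $A_{j+1}=A_j'+A_jA$. The matrix $q^jA_j$ is polynomial of degree $\le jD$.

We assume two properties, for some integer $N\ge1$ and some $R\ge5$. Section 4 proves them for Q-systems.

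**(U1)** If $0<r\le\rho(t)$, then every solution satisfies
$$|r^{N+1}x^{(N+1)}(t)|^2\le R^2\sum_{j=0}^N|r^jx^{(j)}(t)|^2 .$$

**(U2)** If the annulus $r/R<|t-c|<rR$ misses $S$, then the eigenvalues of the monodromy along $|t-c|=r$ have modulus $1$.

Both are preserved by motions of the $t$-plane, by enlarging $S$, by direct sums, and by the reflection $x^\dagger(t)=\overline{x(\bar t)}$.

The letter $C$ denotes quantities bounded by $(\ell DNR)^{O(1)}$. For a compact segment $\sigma\subset\mathbb C\setminus S$, put $L(\sigma)=\int_\sigma|dt|/\rho$. Let $Z_\sigma(g)$ be the number of distinct isolated zeros of $g$ in the interior of $\sigma$, so that $Z_\sigma(0)=0$. Fix a row vector $p\neq0$ of polynomials of degree $\le k$.

**Lemma 3.** *Every solution $x$ along $\sigma$ satisfies*
$$Z_\sigma(\operatorname{Re}px)\le40\ell^3k+C(1+L(\sigma)).$$

*Proof.* We may assume $\sigma\subset\mathbb R$. We regard complex vectors as real ones, with inner product $\langle u,w\rangle=\operatorname{Re}u^*w$, and take exterior products over $\mathbb R$.

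*Step 1: solutions move slowly.* To a solution $x$ attach the vector $\xi=J(t)x$ with components
$$\xi_{a,j}=(t-a)^{j-N}x^{(j)},\qquad a\in S,\quad 0\le j\le N.$$
The matrix $J(t)$ is injective, and $\tilde J=q^NJ$ is polynomial of degree $\le ND$. For $j<N$,
$$(t-a)\xi_{a,j}'=(j-N)\xi_{a,j}+\xi_{a,j+1}.$$
For $j=N$, (U1) with $r=\rho$ gives $|\xi_{a,N}'|\le R|\xi|/\rho$. So there is $\beta\le C$ such that
$$|\xi'|\le\beta|\xi|/\rho\quad\text{for all solutions.}\tag{4}$$

*Step 2: derivatives are inner products.* We have $(px)^{(i)}=p_ix$, where $p_0=p$ and $p_{i+1}=p_i'+p_iA$. The row $q^ip_i$ is polynomial of degree $\le k+iD$. Put $g_x=\operatorname{Re}px$ and $v_i=J(J^*J)^{-1}p_i^*$. Then $v_i(t)$ lies in the image of $J(t)$, and
$$g_x^{(i)}=\langle v_i,\xi\rangle.\tag{5}$$
For $i\le2\ell$, the positive multiple $|q|^{2i}\det(\tilde J^*\tilde J)\,v_i$ is a polynomial in $t$ of degree at most $K=k+C$.

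Put $P_j=v_0\wedge\dots\wedge v_{j-1}$. Let $b\le 2\ell$ be the largest index with $P_b\not\equiv0$. On some subinterval, $v_b$ is a combination of $v_0,\dots,v_{b-1}$ with analytic coefficients. By (5), all the $g_x$ satisfy the same linear equation of order $b$ there. Being analytic, they form a real vector space $G$ of dimension $\le b$.

*Step 3: cutting the segment.* For $j\le b$, the curve $P_j/|P_j|$ meets almost every great hypersphere at most $jK$ times. By Crofton's formula its length is at most $\pi jK$.

Cut $\sigma$ at the at most $bK$ zeros of $P_b$. Cut further so that on each open piece
$$\sum_{j\le b}\operatorname{length}(P_j/|P_j|)+b\beta\int dt/\rho\le1.$$
This can be done with at most $5b^2K+b\beta L(\sigma)+1$ pieces.

*Step 4: one piece.* Pick $t_0$ in a piece. Choose solutions $x_1,\dots,x_b$ whose vectors $\xi_i=Jx_i$ satisfy $\xi_i(t_0)=v_{i-1}(t_0)$. Put $\Xi_j=\xi_1\wedge\dots\wedge\xi_j$.

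At any point $t$, apply (4) to real combinations of $\xi_1,\dots,\xi_j$ that are orthonormal at $t$. This gives $|\Xi_j'|\le j\beta|\Xi_j|/\rho$. Since $\Xi_j(t_0)=P_j(t_0)$, the angle between $P_j$ and $\Xi_j$ is at most $1<\pi/2$ on the whole piece. By (5), the Wronskians
$$W(g_{x_1},\dots,g_{x_j})=\langle P_j,\Xi_j\rangle,\qquad 1\le j\le b,$$
are therefore positive on the piece.

Thus $g_{x_1},\dots,g_{x_b}$ is a basis of $G$, and each nonzero element of $G$ has at most $b-1$ zeros on the piece. This is Pólya's criterion [Pó]. It follows by induction from Rolle's theorem and the identity
$$W\big((g_2/g_1)',\dots,(g_j/g_1)'\big)=W(g_1,\dots,g_j)/g_1^j.$$
Counting the cut points too, we get $Z_\sigma(g_x)\le b\,(5b^2K+b\beta L(\sigma)+1)$ with $b\le2\ell$. ∎

## 3. Zeros in a triangle

**Proposition 4.** *A function $f=px\not\equiv0$ has at most $10^5\nu^2\ell^4k+C$ zeros, with multiplicity, in any open triangle that misses $S$.*

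*Proof.* We use the argument principle in the following form. If $h\not\equiv0$ is holomorphic on a closed polygon, then for any nonzero constants $\gamma_\sigma$,
$$\#\{\text{interior zeros of }h\}\le\frac12\sum_{\text{sides }\sigma}\big(Z_\sigma(\operatorname{Re}\gamma_\sigma h)+1\big).\tag{6}$$
Indeed, on a side write $\gamma_\sigma h=ue^{i\theta}$ with $u,\theta$ real and analytic, allowing $u$ to change sign. The real part is $u\cos\theta$, so the increment of $\theta$ is at most $\pi(Z_\sigma+1)$. Indenting the contour inwards at boundary zeros only adds negative terms.

By exhaustion we may assume that the closed triangle misses $S$. By (6) it suffices to bound $Z_I(\operatorname{Re}f)$ for each side $I$, and we may assume $I\subset\mathbb R$.

Replace $A,q,p$ by $A\oplus A^\dagger$, $qq^\dagger$, $(p,p^\dagger)$. The rank becomes $2\ell$, and $S$ becomes $S\cup\bar S$. Let $V$ be the space of the functions $px$, where $x$ runs over solutions of the new system. It contains $g=(f+f^\dagger)/2$, which equals $\operatorname{Re}f$ on $I$. By Lemma 3, every branch of every $h\in V$ satisfies
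$$Z_\sigma(\operatorname{Re}h)+1\le E:=320\ell^3k+C\qquad\text{whenever }L(\sigma)\le2\log R.\tag{7}$$

*Subdivision.* Cut $I$ at the real parts of the points of $S$, and midway between consecutive real parts. This gives at most $2\nu$ pieces. After a change $t\mapsto\pm(t-c)$ with $c$ real, a given piece lies in $[0,\infty)$ and satisfies $\rho(t)\ge t$.

There are at most $\nu$ intervals $[\,|a|/R,\ |a|R\,]$ with $0\ne a\in S$. Each meets the piece in a segment with $L\le2\log R$, to which (7) applies. The rest of the piece consists of at most $\nu+1$ intervals. Let $\sigma=[r_1,r_2]$ lie in the interior of one of them. We claim that
$$Z_\sigma(g)\le18\ell E.\tag{8}$$

*Proof of (8).* The annulus $r_1/R\le|t|\le r_2R$ misses $S$. By (U2), the monodromy $M$ around it has eigenvalues of modulus $1$. Let $h\in V$ be real on $\sigma$, and let $|\mu|=1$. By Schwarz reflection, $M^{-1}h=\overline{Mh}$ on $\sigma$. So the function
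$$T_\mu h=\frac{\bar\mu M-\mu M^{-1}}{2i}\,h\in V$$
equals $\operatorname{Im}(\bar\mu Mh)$ on $\sigma$, and is again real there.

Take the region between the two squares with vertices $\pm r_j,\pm ir_j$ ($j=1,2$). On its universal cover, apply (6) to the polygon $|\arg t|\le2\pi$. Its interior contains that of $\sigma$.

Sixteen of its sides lie over the squares. On them $\rho\ge r_j(1/\sqrt2-1/5)\ge r_j/2$, so $L\le2\sqrt2<2\log R$ and (7) applies. On the other two sides, $h$ takes the values $Mh$ and $\overline{Mh}$. Hence
$$Z_\sigma(h)\le Z_\sigma(T_\mu h)+1+8E\le Z_\sigma(T_\mu h)+9E.$$
This also holds trivially if $h\equiv0$.

Start from $g$ and apply this inequality $2\ell$ times, with $\mu$ running through the eigenvalues of $M$. Since $2i\,T_\mu=\bar\mu M^{-1}(M+\mu)(M-\mu)$, the final function is zero by the Cayley–Hamilton theorem. This proves (8).

*Summation.* The side $I$ is covered by at most $2\nu(2\nu+1)\le6\nu^2$ intervals, each with at most $18\ell E$ interior zeros of $g$. Including their endpoints, $Z_I(g)+1\le120\nu^2\ell E$. By (6), $f$ has at most $180\nu^2\ell E\le10^5\nu^2\ell^4k+C$ zeros. ∎

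## 4. Uniformity in the parameters

We use the following standard fact.

**Fact.** *Let $\Gamma\subset\mathbb R^\kappa$ be defined by a formula $\forall z\in\mathbb R^2\ \Psi$. Here $\Psi$ is a Boolean combination of $O(1)$ sign conditions on integer polynomials of degree $\le\delta$ and coefficient bit length $\le\tau$, with $\delta,\tau\ge2$. Then for each connected component of $\Gamma$, one of the following holds.*

- *The first coordinate is less than $2^{\tau\delta^{O(\kappa^4)}}$ on the component.*
- *The component contains an **escaping arc**: an arc parametrized for small $\varepsilon>0$ by functions meromorphic at $\varepsilon=0$, whose first coordinate tends to $+\infty$ as $\varepsilon\to0$.*

Indeed, eliminate $z$ [BPR, Theorem 14.16] and describe the component by a quantifier-free formula [BPR, Theorem 16.13]. This gives degrees $\delta^{O(\kappa^3)}$ and bit lengths $\tau\delta^{O(\kappa^3)}$. Projecting to the first axis, again by Theorem 14.16, gives bit lengths $\tau\delta^{O(\kappa^4)}$. A finite supremum is a root of one of the resulting nonzero polynomials, so Cauchy's root bound applies. If the supremum is infinite, the curve selection lemma gives the arc.

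Now let $\Omega$ be a Q-system and $A(t,\lambda)$ its $dt$-component. Let $q\in\mathbb Z[t,\lambda]$ be the least common denominator of $\Omega$, so that $\Sigma\cap\mathbb C^m=\{q=0\}$.

The polynomial $q$ and each nonzero entry of $qA$ divide a product of $m\ell^2$ of the given numerators and denominators. Their degrees are thus at most $D=m\ell^2d$. By Mahler's bound for factors, their coefficients are at most $2^{mD}s^{m\ell^2}$ in absolute value.

**Proposition 5.** *For every $\lambda$ with $q(\cdot,\lambda)\not\equiv0$, the system $x'=A(t,\lambda)x$ satisfies (U1) and (U2) with*
$$N=\ell^2D+\ell,\qquad R=s^{(2D)^{O((m+\ell)^4)}}.$$

*Proof.* Define two sets, in both of which $B>1$ and $r>0$.

- $\Gamma_1$ consists of the $(B,c,\lambda,r,v)$ such that $q(c+rz,\lambda)\ne0$ for $|z|<1$, and the solution with $x(c)=v$ violates the inequality in (U1) at $t=c$, with $B$ in place of $R$.
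- $\Gamma_2$ consists of the $(B,c,\lambda,r)$ such that $q(c+rz,\lambda)\ne0$ for $1/B<|z|<B$.

Since $x^{(j)}(c)=A_j(c,\lambda)v$, the Fact applies to both sets with $\kappa=O(m+\ell)$, $\delta=(2D)^{O(1)}$ and $\tau=(2D)^{O(1)}\log_2 s$. Let $R\ge5$ be the bound it gives. It remains to examine escaping arcs.

Given such an arc, put $\phi(z,\varepsilon)=(c(\varepsilon)+r(\varepsilon)z,\ \lambda(\varepsilon))$, and allow $\varepsilon$ to be complex with $0<|\varepsilon|<\varepsilon_0$ small. For bounded $z$,
$$q\circ\phi=\varepsilon^\alpha\big(q_0(z)+O(\varepsilon)\big),\tag{9}$$
where $\alpha\in\mathbb Z$ and $q_0\not\equiv0$ is a polynomial of degree $\le D$. By Hurwitz's theorem, $q_0$ has no zeros in $|z|<1$ in the case of $\Gamma_1$, and none in $\mathbb C\setminus\{0\}$ in the case of $\Gamma_2$.

**Proof of (U2).** If $(R,c,\lambda,r)\in\Gamma_2$, its component contains an escaping arc. By integrability, the conjugacy class of the monodromy along $|t-c|=r$ is constant on the component. So we may compute it on the arc.

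Here $q_0$ is a monomial. By (9), $q\circ\phi\ne0$ on the region
$$0<|\varepsilon|<\varepsilon_0,\qquad|\varepsilon|\le|z|^{D+1}\le1,$$
because $|\varepsilon|\le\varepsilon_0^{1/(D+1)}|z|^D$ there. This region retracts to a torus. So the monodromies $M_z$ and $M_\varepsilon$ of its two basic loops commute.

Apply quasi-unipotence to the germs $u\mapsto\phi(1,u)$ and $u\mapsto\phi(u,u^{D+1})$. It shows that the eigenvalues of $M_\varepsilon$ and of $M_zM_\varepsilon^{D+1}$ are roots of unity. Hence so are those of $M_z$, as required.

**Proof of (U1).** It suffices to show that $\Gamma_1$ has no escaping arc. Suppose it has one. By (9), the solution
$$Y(z,\varepsilon)=X(\phi(z,\varepsilon))\,X(\phi(0,\varepsilon))^{-1}$$
of $\partial_zY=r\,(A\circ\phi)Y$, $Y(0,\varepsilon)=I$, is holomorphic and single-valued for $|z|<1/2$ and $0<|\varepsilon|<\varepsilon_0$.

*Step 1: $Y$ has at most a pole along $\varepsilon=0$.* For fixed $z$, the matrix $X(\phi(z,\varepsilon))$ solves a meromorphic linear system in $\varepsilon$. By regularity it grows polynomially on rays, hence also in sectors (Gronwall and Phragmén–Lindelöf). So it has the form $\Phi(\varepsilon)\varepsilon^\Lambda$ with $\Phi$ meromorphic, and $Y(z,\cdot)$ has at most a pole.

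The Laurent coefficients of $Y$ in $\varepsilon$ are holomorphic in $z$. Those that do not vanish identically have countably many zeros in all. Choosing $z$ outside these zeros shows that only finitely many negative powers of $\varepsilon$ occur.

*Step 2: reduction to a multiplicity bound.* Put $y=Yv$, so that $\partial_z^jy(0,\varepsilon)=r^jx^{(j)}(c)$. After multiplying $v$ by a power of $\varepsilon$, we may assume that $y$ is holomorphic at $\varepsilon=0$ and that some coordinate, say the first, has $y_1(z,0)\not\equiv0$. We claim that
$$\operatorname{ord}_{z=0}y_1(z,0)\le N.\tag{10}$$
Given (10), the sum $\sum_{j\le N}|\partial_z^jy(0,\varepsilon)|^2$ has a positive limit as $\varepsilon\to0$, while $\partial_z^{N+1}y(0,\varepsilon)$ stays bounded. This contradicts $B\to\infty$.

*Step 3: proof of (10).* Consider the span of the entries of the first row of $Y$ over the field of meromorphic germs in $\varepsilon$. Complete $y_1$ to a basis $w_1=y_1,w_2,\dots,w_b$ holomorphic at $\varepsilon=0$, where $b\le\ell$. Its Wronskian $W$ in $z$ is nonzero. Choose the basis so that the order of $W$ in $\varepsilon$ is minimal.

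Then $W(z,0)\not\equiv0$. Otherwise there would be a relation $\sum\gamma_iw_i(z,0)=0$ with $\gamma_j\neq0$ for some $j>1$. Replacing $w_j$ by $\varepsilon^{-1}\sum\gamma_iw_i$ would lower the order.

Fix a small $\varepsilon\ne0$. Let $F$ be the $b\times\ell$ matrix formed by the first rows of $r^j(A_j\circ\phi)$, $0\le j<b$. The rows of $FY$ are the successive derivatives of the first row of $Y$. So the maximal minors of $FY$ are constant multiples of $W$, not all zero.

By the Cauchy–Binet formula, $W$ divides the maximal minors of $F=(FY)Y^{-1}$. One of these is nonzero, and it is a polynomial of degree $\le\ell^2D$ divided by a power of $q\circ\phi$. Hence $W(\cdot,\varepsilon)$ has at most $\ell^2D$ zeros near $0$, with multiplicity. By Hurwitz's theorem the same holds for $W(\cdot,0)$. Finally, $W$ is linear in $y_1,\dots,\partial_z^{b-1}y_1$, so $\operatorname{ord}_{z=0}y_1(z,0)\le\ell^2D+b-1\le N$. ∎

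**Proof of Theorem 1.** Fix $\lambda$. If $q(\cdot,\lambda)$ has no zeros, let $r\to\infty$ in (U1). This shows that all solutions are polynomials of degree $\le N$, so (1) has at most $k+N$ isolated zeros.

Otherwise, stack the columns of $X$. This writes (1) as $px$ for the direct sum of $\ell$ copies of $x'=A(t,\lambda)x$. Apply Proposition 4 in rank $\ell^2$, with $N$ and $R$ from Proposition 5. ∎

## 5. Abelian integrals

We use the same two known facts as [BD]. They concern the forms $\omega_{ij}=x^{i+1}y^j\,dy$, $0\le i,j<n$, and polynomials $H(x,y)$ of degree $n+1$.

- The periods of the $\omega_{ij}$ on $\{H=0\}$, as functions of the coefficients of $H$, form a fundamental matrix of a Q-system $\Omega$. It has $\ell=n^2$, $m,d=O(n^2)$ and $s\le2^{\mathrm{Poly}(n)}$ [BNY, §2 and Appendix A].
- For generic $H$, every polynomial 1-form of degree $\le e$ equals $\sum p_{ij}(H)\omega_{ij}+u\,dH+dv$, where $u,v,p_{ij}$ are polynomials and $\deg p_{ij}\le e$ ([Ga]; [IY, §26]).

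For generic $H$, an Abelian integral over $\{H=t\}$ therefore has the form (1) with $k=e$. The system has at most $D=O(n^8)$ singular points on the $t$-line.

**Proof of Corollary 2.** Take any $H$, any $\omega$, and finitely many isolated zeros of $\int_{\delta_t}\omega$. The integral extends holomorphically to a thin rectangle $U$ containing them, and depends holomorphically on small complex perturbations of $H$ and $\omega$. By Hurwitz's theorem, these zeros persist under such perturbations, counted with multiplicity.

Perturb $H$ to be generic. Then add a small multiple of $x\,dy$ to $\omega$ so that no zero is a singular point. This is possible because $\int x\,dy$ is close to the signed area of an oval, and so is nonzero on $U$.

Draw parallel lines through the singular points, avoiding the zeros. They cut the plane into at most $D+1$ open strips and half-planes, each meeting $U$ in a convex set. Any finite subset of one of these regions lies in a triangle inside that region. So the number of zeros is at most $(D+1)\,\mathcal N_e(\Omega)$, and Theorem 1 gives the stated bound. ∎
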